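\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs}
\usepackage[round]{natbib}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{^{\rm T}}
\def\x{{\bf x}}
\def\w{{\bf w}}
\def\s{{\bf s}}
\def\uu{{\bf u}}
\def\B{{\bf B}}
\def\W{{\bf W}}
\def\X{{\bf X}}
\def\I{{\bf I}}
\def\J{{\bf J}}
\def\HH{{\bf H}}
\def\U{{\bf U}}
\def\0{{\bf 0}}
\def\bb{{\bm\beta}}
\def\ba{{\bm\alpha}}
\def\bg{{\bm\gamma}}
\def\bG{{\bm\Gamma}}
\def\bt{{\bm\theta}}
\def\bD{{\bm\Delta}}
\def\bo{{\bm\omega}}
\def\bO{{\bm\Omega}}
\def\bP{{\bm\Psi}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\wh{\widehat}
\def\wt{\widetilde}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\logit}{logit}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
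\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newenvironment{Assumption}[1]{\par\medskip\noindent{\bf Assumption #1:}}{\par\medskip}

\begin{document}

\begin{center}
\LARGE Complex-Weighted Estimation and Inference for Semiparametric Regression Models\\ up to the Optimal Dimension
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study regression models $f\{Y|\x\T\bb+m(z),\phi\}$ with deterministic covariates, a dense coefficient $\bb$ of dimension $p$, a dispersion $\phi$, and a function $m(\cdot)$ that is approximated by a spline with $N$ knots. For generalized partially linear models, \citet{zhang} obtain efficient inference on $\bb$ when $p^2\log(n)/n\to0$. Apart from the spline error, their bias is of order $\{(p+N)/n\}^{3/2}$. We introduce an estimator that solves the score equations with random complex weights whose mean is one and whose higher moments all vanish. Apart from the spline error, its bias is of order $\exp\{-cn/(p+N)\}$ for both $\bb$ and $\phi$, and it gives efficient inference throughout the range $p+N\le cn/\log(n)$. The results also cover non-canonical links and misclassified responses, and need only that $m(\cdot)$ have smoothness above $1/2$. The dimension range and the exponent of the bias are optimal up to constants, and the smoothness condition is sharp. In particular, when $p\ge 36n/\log(n)$ there are logistic designs on which no estimator of a single coefficient is uniformly $\sqrt n$-consistent.
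\end{abstract}

\section{Introduction}

\subsection{Background}

A regression with many covariates can give misleading confidence intervals (CIs) even when every coefficient is estimated consistently. In a nonlinear model with $p$ covariates, the bias of the maximum likelihood estimator (MLE) of a contrast is typically of order $p/n$. It therefore overtakes the standard error once $p$ exceeds $\sqrt n$.

We examine this problem for independent responses $Y_i$ with laws $f\{\cdot|\x_i\T\bb+m(z_i),\phi\}$. Here $\x_i\in\R^p$ and $z_i\in[0,1]$ are fixed, and $\bb$, $m(\cdot)$ and $\phi$ are unknown. The leading example is the generalized partially linear model (GPLM),
\begin{equation}\label{gplm}
f(y|\nu,\phi)=\exp[\{y\nu-b(\nu)\}/\phi+c(y,\phi)].
\end{equation}
Another is logistic regression whose labels are flipped with known probabilities.

\citet{zhang} proposed the SABRE estimator for these models. It matches a B-spline MLE to its expectation under the spline model. For GPLMs with $N$ knots of spacing $h$ and with $m(\cdot)$ of smoothness $q\ge2$, they show that each coordinate of its estimate of $\bb$ has bias
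$\mathcal O\{h^q+(p+N)^{3/2}n^{-3/2}\}$, and that the estimate is asymptotically normal and efficient. Their theory requires $p^2\log(n)/n\to0$ and $N^2\log^2(n)/n\to0$. It leaves open how small the bias can be made and how large $p$ can be. We answer both questions.

\subsection{Related Works}

Conditions of the type $p^2/n\to0$ are classical for uncorrected estimators \citep{portnoy,heshao}. For $Z$-estimators from independent and identically distributed (iid) data, including generalized linear models, \citet{lin} show that the jackknife extends the range to about $p=n^{2/3}$. When $p$ is proportional to $n$, \citet{sur} describe the logistic MLE under Gaussian covariates.

Corrections of higher order include higher-order influence functions \citep{robins}, iterated bootstrap chains \citep{kolt}, and moment functions that are orthogonal to a chosen order \citep{bonhomme}. The widest general range we know of is due to \citet{chang}. They treat infinitely smooth functionals of the mean of iid observations, given a pilot estimator and bounds on all derivatives. They obtain asymptotic normality when $p\log^2(n)=o(n)$, with applications to precision matrices and linear projection parameters. Their moment conditions are weaker than ours, and their problem is different. In ours the observations are not identically distributed, the target is defined by nonlinear equations, and no pilot is assumed. For panels with fixed effects, \citet{dhaene} study approximate functional differencing, and \citet{cfhn} show that identified sets can shrink exponentially in the number of periods.

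Our construction draws on two earlier ideas. Estimating equations with real random weights underlie the generalized bootstrap \citep{chatterjee}. Adding imaginary noise to cancel Gaussian measurement error is due to \citet{stefanski} and \citet{novick}. We have not found the complex multiplicative weights used here in earlier work. The upper bounds use Lindeberg's replacement method and leave-one-out perturbations, the latter as in \citet{elkaroui}. The main lower bound uses moment-matching priors \citep{lepski,cailow} and the link between binomial bias and polynomial approximation (see \citealt{jiao}).

\subsection{Contributions}

We propose the \textit{complex-weighted estimator} (CWE). It needs no pilot, no sample splitting, no bias formula and no simulation of responses. Table~\ref{tab} compares its guarantees with those of SABRE.

\begin{table}[ht]
\centering\small
\caption{Conditions and orders of magnitude for the two estimators. The last two rows assume $nh^{2q}\to0$, which is implied by the conditions of \citet{zhang}.}\label{tab}
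\medskip
\begin{tabular}{lll}
\toprule
 & SABRE \citep{zhang} & CWE\\
\midrule
Dimension & $p^2\log(n)/n\to0$ & $p\le cn/\log(n)$\\
Knots & $N^2\log^2(n)/n\to0$ & $N\le cn/\log(n)$\\
Bias for $\bb$ & $h^q+(p+N)^{3/2}n^{-3/2}$ in $\ell_\infty$ & $h^q+e^{-cn/(p+N)}$ in $\ell_2$\\
Bias for $\phi$ & $\{(p+N)^{1/2}h^q+(p+N)^2n^{-3/2}\}\log(n)$ & $h^q+e^{-cn/(p+N)}$\\
Error for $\phi$ & $(p+N)^{1/2}n^{-1/2}$ & $n^{-1/2}$\\
Efficiency for $\bb$ & $q\ge2$ & $q>1/2$\\
\bottomrule
\end{tabular}
\end{table}

We also prove lower bounds that hold for all estimators. They show that the order $n/\log(n)$, the order $n/p$ of the exponent in the bias, and the condition $q>1/2$ cannot be improved over this model class. Finally, our theory covers the misclassified logistic model, which is the main application in \citet{zhang} but lies outside their theorems. The gains come from a new estimator, and we make no claim about SABRE outside its established range.

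\subsection{Organization and Notation}

Section~\ref{sec:meth} defines the CWE. Section~\ref{sec:theory} states the upper and lower bounds, and Section~\ref{sec:concl} discusses what remains open. All proofs are in Supplements~A to~E.

We write $[n]\equiv\{1,\ldots,n\}$ and take $n\ge3$. The symbol $\|\cdot\|$ is the Euclidean norm of a real or complex vector, or the operator norm of a matrix. Transposition $\T$ does not conjugate, and $^*$ is the conjugate transpose. For complex $Z$, $\var(Z)\equiv\E|Z-\E Z|^2$. Positive constants $c,C$ may change from line to line. They depend only on the fixed quantities in the assumptions, and never on $n$, $p$, $N$ or the number $M$ of weight vectors.

\section{Methodology}\label{sec:meth}

\subsection{B-spline Approximating Model and Estimating Functions}

Let $\B(z)\in\R^K$ be the B-spline basis of order $r$ with $N\ge1$ interior knots, so that $K=N+r$. We replace $m(z)$ by $\B(z)\T\ba$ and put
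\[
\bg\equiv(\bb\T,\ba\T)\T,\qquad \w_i\equiv\{\x_i\T,\B(z_i)\T\}\T,\qquad d\equiv p+K.
\]
Let $\W$ be the $n\times d$ matrix with rows $\w_i\T$. The true parameters are $\bb_0$, $m_0(\cdot)$ and $\phi_0$, and $\nu_i\equiv\x_i\T\bb_0+m_0(z_i)$.

The method takes a score function $\psi(y,t)$ for the linear predictor and a moment function $\varpi(y,t)$ for the dispersion. If $\E(Y_i)=g(\nu_i)$ and $\var(Y_i)=\phi_0V(\nu_i)$, the natural choices are
\begin{equation}\label{quasi}
\psi(y,t)=\frac{g'(t)\{y-g(t)\}}{V(t)},\qquad \varpi(y,t)=\frac{\{y-g(t)\}^2}{V(t)}.
\end{equation}
In \eqref{gplm} we have $g=b'$ and $V=b''$. If $\phi_0$ is known, one may take $\varpi\equiv\phi_0$.

We allow complex linear predictors. For a compact interval $\cI$ that contains the $\nu_i$, and a small fixed $a_0>0$, define
\[
\cD\equiv\{t\in\C:\re t\in\cI,\ |\im t|\le a_0\},\qquad
\bG\equiv\{\bg\in\C^d:\w_i\T\bg\in\cD\text{ for all }i\in[n]\}.
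\]

\subsection{The Complex-Weighting Methodology}

Let $\Theta$ have density $(1+\cos\vartheta)/(2\pi)$ on $[-\pi,\pi]$, and let $\omega\equiv2e^{\mathrm i\Theta}$. Then
\[
|\omega|=2,\qquad \E(\omega)=1,\qquad \E(\omega^k)=0\quad\text{for every }k\ge2 .
\]
Suppose $F$ is holomorphic on $\{|\omega|<2\}$ and continuous on its closure. Expanding $F(x\omega)$ in a power series and letting $x\uparrow1$ gives
\begin{equation}\label{key}
\E\{F(\omega)\}=F(0)+F'(0).
\end{equation}

Draw $\bo=(\omega_1,\ldots,\omega_n)$ iid from this law, independently of the data, and set
\[
\U(\bg;\bo)\equiv\sum_{i=1}^n\omega_i\,\psi(Y_i,\w_i\T\bg)\,\w_i .
\]
Let $\wh\bg(\bo)$ be a measurable minimizer of $\|\U(\cdot;\bo)\|$ over $\bG$, so that it is a root whenever one exists. Let
\[
\wh\phi(\bo)\equiv n^{-1}\sum_{i=1}^n\omega_i\,\varpi\{Y_i,\w_i\T\wh\bg(\bo)\}.
\]
Given $M\ge1$ independent weight vectors, the CWE is
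\[
\wh\bg=(\wh\bb\T,\wh\ba\T)\T\equiv\frac1M\sum_{l=1}^M\re\wh\bg(\bo^{(l)}),\qquad
\wh\phi\equiv\frac1M\sum_{l=1}^M\re\wh\phi(\bo^{(l)}).
\]

To see why the bias disappears, view the root as a function of $\omega_i$ alone. By \eqref{key}, its average over $\omega_i$ is the leave-one-out root plus a term that is \textit{linear} in $\psi(Y_i,\cdot)$. Replacing $\psi(Y_i,\cdot)$ by its expectation therefore leaves the mean of the root unchanged. After $n$ replacements we reach a weighted population equation. Up to spline error, the truth solves that equation whatever the weights. The work lies in showing that a well-behaved root exists along the way.

\section{Theory}\label{sec:theory}

\subsection{B-spline Approximation}

\begin{Assumption}{S.1}
The function $m_0(\cdot)$ lies in a fixed H\"older ball of order $q>0$ on $[0,1]$. The spline order $r\ge q$ is fixed.
\end{Assumption}

\begin{Assumption}{S.2}
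The largest knot spacing $h$ is at most a constant times the smallest.
\end{Assumption}

These conditions give $h\asymp N^{-1}$. By \citet{deboor}, there is an $\ba_0$ with
\begin{equation}\label{delta}
\delta\equiv\sup_{z\in[0,1]}|\B(z)\T\ba_0-m_0(z)|\le Ch^q .
\end{equation}
We put $\bg_0\equiv(\bb_0\T,\ba_0\T)\T$.

\subsection{Roadmap and Scope of the Theory}

The analysis has four steps.
\begin{itemize}
\item Step 1: We study roots whose fitted values are uniformly close to the truth, and bound their response to a change in one observation (Supplement~A).
\item Step 2: We show that such a root exists with overwhelming probability (Supplement~B). We start from the population equation and switch on each observation with probability $\tau$. By \eqref{key} the root has almost no drift in $\tau$, so a soft maximum of its fitted values grows slowly.
\item Step 3: We show that $\bG$ contains no other root (Supplement~C).
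\item Step 4: The same interpolation gives the bias, and the Efron--Stein inequality gives the variance and a linear expansion (Supplement~D).
\end{itemize}
No Taylor expansion beyond second order is needed. The model enters through the following conditions, in which primes denote derivatives in $t$.

\begin{Assumption}{M.1}
The functions $\psi(y,\cdot)$ and $\varpi(y,\cdot)$ are holomorphic on a fixed open set containing $\cD$, and are real for real $t$. On that set $|\psi(y,t)|\le\zeta(y)$ and $|\varpi(y,t)|\le\zeta(y)^2$, where $\zeta\ge1$ and $\E\exp\{\zeta(Y_i)/C_0\}\le2$ for all $i$.
\end{Assumption}

\begin{Assumption}{M.2}
For all $i$, $\E\psi(Y_i,\nu_i)=0$ and $\E\varpi(Y_i,\nu_i)=\phi_0$. Moreover,
$\re\{\E\psi(Y_i,t)/(\nu_i-t)\}\ge c_0>0$ for $t\in\cD\setminus\{\nu_i\}$.
\end{Assumption}

\begin{Assumption}{M.3}
There is a known positive Lipschitz function $\iota$ on $\cI$ such that $-\E\psi'(Y_i,\nu_i)=\iota(\nu_i)$ and $\E\{\psi(Y_i,\nu_i)^2\}=\phi_0\iota(\nu_i)$.
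\end{Assumption}

All three hold for \eqref{quasi} if the $Y_i$ are uniformly sub-exponential, $g$ and $V$ are real analytic near $\cI$, $g'\ne0$ and $V>0$ on $\cI$, and $a_0$ is small. Indeed, take $\zeta(y)=C(1+|y|)$ and $\iota=(g')^2/V$. The ratio in M.2 equals
\[
\frac{g'(t)}{V(t)}\int_0^1g'\{t+x(\nu_i-t)\}\,dx .
\]
It is bounded below for $t\in\cI$, so by continuity its real part is bounded below on $\cD$.

In particular, they hold for the GPLM \eqref{gplm} whenever $\cI$ is interior to the natural parameter space and $\phi_0$ lies in a fixed compact subset of $(0,\infty)$. They also hold for logistic regression with known false positive and false negative rates whose sum is below one. There $g=\mathrm{FPR}+(1-\mathrm{FPR}-\mathrm{FNR})\logit^{-1}$, $V=g(1-g)$ and $\phi_0=1$. In both cases $\psi/\phi_0$ is the likelihood score.

\subsection{Asymptotic Properties}

Let $\bO\equiv\mathrm{diag}(\I_p,N^{-1/2}\I_K)$, as in \citet{zhang}.

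\begin{Assumption}{P.1}
We have $(p+N)\log(n)\le c_*n$ and $(p+N)^{1/2}h^q\le c_*$. Here $c_*>0$ is a sufficiently small constant, determined by the fixed quantities in the other assumptions.
\end{Assumption}

\begin{Assumption}{P.2}
The interval $\cI$ is fixed, and the $\nu_i\in\cI$ are bounded away from its endpoints. The dispersion $\phi_0$ lies in a fixed compact subset of $(0,\infty)$.
\end{Assumption}

\begin{Assumption}{C.1}
We have $\max_i\|\x_i\|^2\le Cp$ and $\lambda_{\min}(n^{-1}\bO^{-1}\W\T\W\bO^{-1})\ge c$.
\end{Assumption}

Assumption P.1 is much weaker than the rate conditions of \citet{zhang}. The other two make explicit what is implicit there. First, those authors take the response variance to be bounded above and below, which for logistic and Poisson models means bounded $\nu_i$. Second, they list separate eigenvalue conditions for $\x_i$ and $\B(z_i)$. Some joint condition is indispensable, since otherwise $x_{i1}=z_i$ is allowed and $\beta_1$ is not identified.

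We do not use their condition $\sup_{\|\s\|=1}\sum_i|\s\T\x_i|^4=\mathcal O(n)$. It has to be dropped in any extension beyond $\sqrt n$: taking $\s$ parallel to the longest $\x_i$ shows that it forces $p^2=\mathcal O(n)$.

We call S.1, S.2, M.1, M.2, P.1, P.2 and C.1 the \textit{basic assumptions}. The first result shows that the root is well defined and can be computed.

\begin{Proposition}[Uniqueness and computation]\label{prop:unique}
Under the basic assumptions, with probability at least $1-C\exp\{-cn/(p+N)\}$, the function $\U(\cdot;\bo)$ has exactly one root in $\bG$. On the same event, for a small constant $\epsilon_0>0$, the iteration
\[
\bg\leftarrow\Pi_{\bG}\{\bg+\epsilon_0(\W\T\W)^{-1}\U(\bg;\bo)\}
\]
reduces the distance to the root by a constant factor at each step, from any start in $\bG$. The distance and the projection $\Pi_\bG$ refer to the norm $\|\W\cdot\|$.
\end{Proposition}

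Each projection is a convex quadratic program. The next three theorems hold for every $M\ge1$, with expectations taken over both data and weights.

\begin{Theorem}[Convergence rates of $\wh\bb$ and $\wh\phi$]\label{thm:rate}
Under the basic assumptions,
\[
\E\|\wh\bb-\bb_0\|^2\le C(p/n+h^{2q}),\qquad \E(\wh\phi-\phi_0)^2\le C(1/n+h^{2q}).
\]
\end{Theorem}

\begin{Theorem}[Bias orders of $\wh\bb$ and $\wh\phi$]\label{thm:bias}
Under the basic assumptions,
\[
\|\bO\{\E(\wh\bg)-\bg_0\}\|+|\E(\wh\phi)-\phi_0|\le Ch^q+C\exp\Big(-\frac{cn}{p+N}\Big).
\]
In particular, the same bound holds for $\|\E(\wh\bb)-\bb_0\|$.
\end{Theorem}

In the range of \citet{zhang}, the exponential term is smaller than every power of $n$. Since additional knots now cost almost nothing in bias, the spline term can be reduced as well.

\begin{Corollary}\label{cor}
Under the basic assumptions, if $N\asymp n/\log(n)$, then the biases of $\wh\bb$ and $\wh\phi$ are $\mathcal O[\{\log(n)/n\}^q]$.
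\end{Corollary}

This follows because the exponential term is at most $n^{-c/c_*}\le n^{-q}$. We next turn to inference.

\begin{Theorem}[Asymptotic normality of $\wh\bb$]\label{thm:clt}
Suppose the basic assumptions and M.3 hold. Let $\wt\X$ and $\wt\B$ have rows $\iota(\nu_i)^{1/2}\x_i\T$ and $\iota(\nu_i)^{1/2}\B(z_i)\T$. For a unit vector $\s\in\R^p$ put
\[
\sigma_{n,\s}^2\equiv n\phi_0\,\s\T\big[\wt\X\T\{\I_n-\wt\B(\wt\B\T\wt\B)^{-1}\wt\B\T\}\wt\X\big]^{-1}\s .
\]
Then
\[
\sup_{x\in\R}\left|\Pr\left\{\frac{\sqrt n\,\s\T(\wh\bb-\bb_0)}{(1+1/M)^{1/2}\sigma_{n,\s}}\le x\right\}-\Pr\{\mathcal N(0,1)\le x\}\right|
\le C\Big(\frac{p+N}{n}+nh^{2q}\Big)^{1/3}.
\]
If $nh^{2q}\to0$, the right side tends to zero. In that case, replacing $(\phi_0,\nu_i)$ by $(\wh\phi,\w_i\T\wh\bg)$ gives a ratio-consistent estimator of $\sigma_{n,\s}^2$.
\end{Theorem}

For a likelihood score, $\sigma^2_{n,\s}$ is the information bound of the spline model. It is asymptotically the efficient variance in Theorem~4 of \citet{zhang}. The CWE attains it when $M\to\infty$, however slowly, and gives valid CIs even for $M=1$. The factor $1+1/M$ is the one familiar from indirect inference \citep{gourieroux}. The conditions $nh^{2q}\to0$ and $N\log(n)\le c_*n$ are compatible exactly when $q>1/2$.

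\subsection{Optimality}

The lower bounds concern the partially linear logistic model. They allow arbitrary estimators, including randomized ones.

\begin{Theorem}[Optimality of the bias and of the dimension range]\label{thm:lower}
Let $n$ be even and $p\le n/2$. There is a design that satisfies C.1 for all $N\le cn$ and has the following property. Let $m_0=0$, and let suprema range over all $\bb$ with $\max_i|\x_i\T\bb|\le1$. Then every estimator $\check\beta_1$ of $\beta_1$ satisfies:
\begin{enumerate}
\item[(i)] $\sup_\bb|\E_\bb(\check\beta_1)-\beta_1|\ge\frac12e^{-9n/p}$, if its expectation exists;
\item[(ii)] $\sup_\bb\Pr_\bb(|\check\beta_1-\beta_1|\ge n^{-1/4}/4)\ge\frac12-16\sqrt n/p$, if $p\ge36n/\log(n)$.
\end{enumerate}
\end{Theorem}

Part (i) matches the exponential term of Theorem~\ref{thm:bias} when $N=\mathcal O(p)$. Part (ii) and Theorem~\ref{thm:clt} place the threshold for $\sqrt n$-inference at $p\asymp n/\log(n)$. This is a worst-case statement, and special models or designs may allow larger $p$.

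\begin{Proposition}[Optimality of the smoothness condition]\label{prop:smooth}
Let $n$ be even and $p=1$. There is a design that satisfies C.1 for all $N\le cn$ on which two pairs $(\beta,m)$ give the same law of the data. Both pairs satisfy S.1 and P.2, and their values of $\beta$ differ by $cn^{-q}$.
\end{Proposition}

Thus Corollary~\ref{cor} is optimal for $\bb$ up to its logarithmic factor. For $q\le1/2$, no estimator has a centered normal limit at rate $\sqrt n$ uniformly over the H\"older ball.

\section{Conclusions}\label{sec:concl}

Complex weights with vanishing higher moments remove the bias of the spline MLE to all orders at once. They extend efficient inference from $p$ of order below $\sqrt n$ to $p$ of order $n/\log(n)$, and no method can go further over all designs.

Several questions remain. We have not identified the best constant in the threshold, nor shown that the rate $e^{-cn/p}$ is attainable beyond it. Our efficiency result does not cover an unknown $\phi$ that enters the score other than as a factor, as in negative binomial regression. Finally, the constants in the proofs are not optimized, and we have not studied the CWE numerically.

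\section*{Supplement A: Local Roots}

The basic assumptions are in force in Supplements A to D.

\subsection*{A.1 Normalization}

Put
\[
\uu_i\equiv(\W\T\W)^{-1/2}\w_i,\qquad \bt\equiv(\W\T\W)^{1/2}(\bg-\bg_0),\qquad \kappa\equiv\max_i\|\uu_i\|^2 .
\]
Then $\sum_i\uu_i\uu_i\T=\I_d$. Since $\|\B(z)\|\le1$, Assumption C.1 gives
\begin{equation}\label{norm}
1/n\le\kappa\le C(p+N)/n,\qquad \|\bO(\bg-\bg_0)\|\le Cn^{-1/2}\|\bt\|.
\end{equation}
By P.1, the quantities $\kappa\log(n)$, $\delta$ and $\sqrt{n\kappa}\,\delta$ are at most $Cc_*$.

We choose small constants $\rho,\varsigma,c_2,c_*\in(0,1)$, in that order. A quantity is \textit{negligible} if it is at most $Cn^Ce^{-c/\kappa}$. Because $c_*$ is chosen last, each negligible quantity below is at most $Ce^{-c/(2\kappa)}$, and also at most $Cn^{-2}$.

For $a_i\in\C$ and $b_i\ge0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
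\begin{split}
\Big\|\sum_ia_ib_i\uu_i\uu_i\T\Big\|&\le\max_i|a_i|\,\Big\|\sum_ib_i\uu_i\uu_i\T\Big\|,\\
\Big\|\sum_ia_ib_i\uu_i\Big\|^2&\le\Big\|\sum_ib_i\uu_i\uu_i\T\Big\|\sum_ib_i|a_i|^2 .
\end{split}
\end{equation}
Define
\[
|\bt|_\infty\equiv\max_j\max(|\re\uu_j\T\bt|,|\im\uu_j\T\bt|)\le\sqrt\kappa\,\|\bt\|,\qquad
\cB(x)\equiv\{\bt\in\C^d:|\bt|_\infty\le x\}.
\]
Let $\cD_i\equiv\cD-\w_i\T\bg_0$. By P.2, for small $\rho$ and $\delta$, we have $\uu_i\T\bt\in\cD_i$ for all $i$ and all $\bt\in\cB(4\rho)$.

\subsection*{A.2 Configurations}

A \textit{configuration} is a list $\xi=\{(\omega_i,y_i)\}_{i\in[n]}$ with $|\omega_i|\le2$. Each $y_i$ is either a response value or a symbol $\star$, which marks an observation replaced by its expectation. Put
\[
\psi_i(y,t)\equiv\psi(y,\w_i\T\bg_0+t),\qquad \psi_i(\star,t)\equiv\E\psi_i(Y_i,t),
\]
and define $\varpi_i$ in the same way. Let $\zeta_i\equiv\zeta(y_i)$, or $\zeta_i\equiv\E\zeta(Y_i)\le C_0$ if $y_i=\star$. By Cauchy's estimates, $\psi_i(y_i,\cdot)$ and its first two derivatives are bounded by $C\zeta_i$ on $\cD_i$. The same holds for $\varpi_i$ with the bound $C\zeta_i^2$. Define
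\[
\bP(\bt)\equiv\sum_i\omega_i\psi_i(y_i,\uu_i\T\bt)\uu_i,\qquad
\J(\bt)\equiv-\sum_i\omega_i\psi_i'(y_i,\uu_i\T\bt)\uu_i\uu_i\T,
\]
and $\HH\equiv-\sum_i\E\psi'(Y_i,\nu_i)\uu_i\uu_i\T$. Letting $t\to\nu_i$ in M.2 gives $c_0\I\preceq\HH\preceq C\I$.

If $\bP$ has exactly one root in $\cB(4\rho)$, we call it the \textit{local root} $\bt^\circ(\xi)$. Otherwise we set $\bt^\circ(\xi)=\0$. Let
\[
Q(\xi)\equiv n^{-1}\sum_i\omega_i\varpi_i\{y_i,\uu_i\T\bt^\circ(\xi)\}.
\]
For every configuration,
\begin{equation}\label{crude}
\|\bt^\circ\|\le C\sqrt n,\qquad |Q|\le Cn^{-1}\sum_i\zeta_i^2 .
\end{equation}

Put $C_1\equiv C_0+1$. We call $\xi$ \textit{regular} if
\begin{equation}\label{reg}
\max_i\zeta_i\le\varsigma/\kappa,\qquad \Big\|\sum_i\zeta_i\uu_i\uu_i\T\Big\|\le C_1,\qquad \|\J(\0)-\HH\|\le c_0/8 .
\end{equation}
We call it \textit{good} if it is regular and has a root in $\cB(3\rho)$. A \textit{neighbor of $\xi$ at $i$} is obtained by replacing $(\omega_i,y_i)$ with an entry $(\omega_i',y_i')$ whose envelope satisfies $\zeta_i'\le\varsigma/\kappa$. We then write $\bar\zeta_i\equiv\zeta_i+\zeta_i'$.

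For $\tau\in[0,1]$, let $\Pr_\tau$ be the following law. The $\omega_i$ are the weights of Section~\ref{sec:meth}. Independently for each $i$, $y_i=Y_i$ with probability $\tau$ and $y_i=\star$ otherwise. The observed problem is $\tau=1$.

\begin{Lemma}\label{lem:reg}
There is $c_1>0$, depending on $\varsigma$, such that for all $\tau$ and $i$,
\[
\Pr\nolimits_\tau(\xi\text{ is not regular})\le Cne^{-c_1/\kappa},\qquad
\E[\zeta(Y_i)^41\{\zeta(Y_i)>\varsigma/\kappa\}]\le Ce^{-c_1/\kappa}.
\]
\end{Lemma}

\begin{proof}
The second bound, and the probability of the first condition in \eqref{reg}, follow from M.1. For the rest we use Theorem~6.2 of \citet{tropp}. It states that if ${\bf A}_i$ are independent centered symmetric $d\times d$ matrices with $\E{\bf A}_i^k\preceq\frac12k!R^{k-2}{\bf V}_i$ for all $k\ge2$, then
\[
\Pr\Big\{\lambda_{\max}\Big(\sum_i{\bf A}_i\Big)\ge x\Big\}\le d\exp\Big\{-\frac{x^2}{2\|\sum_i{\bf V}_i\|+2Rx}\Big\}.
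\]
Take ${\bf A}_i=\pm X_i\uu_i\uu_i\T$, where $X_i$ is the centered version of $\zeta_i$, or of the real or imaginary part of $\omega_i\psi_i'(y_i,0)$. These variables are uniformly sub-exponential, so we may take $R=C\kappa$ and ${\bf V}_i=C\kappa\uu_i\uu_i\T$. It remains to note that $d\le n$, $\E_\tau\zeta_i\le C_0$ and $\|\E_\tau\J(\0)-\HH\|\le C\delta$.
\end{proof}

\subsection*{A.3 Changing One Observation}

The next two lemmas are deterministic. Their constants $C$ do not depend on $\rho$ or $\varsigma$.

\begin{Lemma}\label{lem:local}
Let each of $\xi$ and $\xi'$ be regular or a neighbor of a regular configuration.
\begin{enumerate}
\item[(a)] On $\cB(4\rho)$ we have $\|\J(\bt)-\HH\|\le c_0/2$, and $\bP$ has at most one root there.
\item[(b)] If $\bt_1\in\cB(3\rho)$ and $2\sqrt\kappa\|\bP(\bt_1)\|\le c_0\rho$, then the local root exists and lies within distance $2\|\bP(\bt_1)\|/c_0$ of $\bt_1$.
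\item[(c)] Suppose $\xi$ and $\xi'$ differ only at $i$, and $\xi$ has a root $\bt\in\cB(3\rho)$. Then $\xi'$ has a local root $\bt+\bD_i$ with $\|\bD_i\|\le C\sqrt\kappa\,\bar\zeta_i$ and $|\bD_i|_\infty\le\min(C\kappa\bar\zeta_i,\rho/2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Passing to a neighbor changes the two matrices in \eqref{reg} by at most $C\varsigma$. By \eqref{cs}, $\|\J(\bt)-\J(\0)\|\le C\rho$ on $\cB(4\rho)$. This gives the bound in (a) for small $\rho$ and $\varsigma$. Hence $\bt\mapsto\bt+\HH^{-1}\bP(\bt)$ is $\frac12$-Lipschitz on the convex set $\cB(4\rho)$, and has at most one fixed point there.

In (b), the Euclidean ball of radius $2\|\bP(\bt_1)\|/c_0$ about $\bt_1$ lies in $\cB(4\rho)$ and is mapped into itself. It therefore contains a fixed point.

In (c), the function $\bP$ of $\xi'$ has norm at most $2\sqrt\kappa\,\bar\zeta_i$ at $\bt$, and $\kappa\bar\zeta_i\le2\varsigma$. Apply (b), with $\varsigma\le c_0\rho/16$.
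\end{proof}

If every $y_i=\star$, then M.2 and \eqref{cs} give $\|\bP(\0)\|\le C\sqrt n\,\delta$. By (b), a regular configuration of this kind is good, and
\begin{equation}\label{start}
\|\bt^\circ\|\le C\sqrt n\,\delta,\qquad |\bt^\circ|_\infty\le C\sqrt{n\kappa}\,\delta\le\rho/4 .
\end{equation}

Now let $\xi$ be good, with root $\bt$, and write $t_k\equiv\uu_k\T\bt$ and $\J\equiv\J(\bt)$. For a neighbor at $i$, expand its equation about $\bt$ to get
\begin{equation}\label{loo}
\bD_i=\J^{-1}\uu_ib_i+{\bf R}_i,\qquad {\bf R}_i=\J^{-1}\sum_k\uu_kr_{ki},\qquad |r_{ki}|\le C\zeta_k|\uu_k\T\bD_i|^2 .
\end{equation}
Here $r_{ki}$ is the Taylor remainder of $\omega_k\psi_k(y_k,\cdot)$ at $t_k$, and
\[
b_i\equiv\omega_i'\psi_i(y_i',t_i+\uu_i\T\bD_i)-\omega_i\psi_i(y_i,t_i+\uu_i\T\bD_i),\qquad |b_i|\le2\bar\zeta_i .
\]

\begin{Lemma}\label{lem:sens}
Let $\xi$ be good and $\s\in\C^d$. With suprema taken over all neighbors at $i$,
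\[
\sum_i\sup\frac{|\s\T\bD_i|^2}{\bar\zeta_i^2}\le C\|\s\|^2,\qquad
\sum_i\sup\frac{|\s\T{\bf R}_i|^2}{\bar\zeta_i^4}\le C\kappa^2\|\s\|^2 .
\]
\end{Lemma}

\begin{proof}
It suffices to treat an arbitrary choice of one neighbor for each $i$. Put
\[
v_k\equiv\s\T\J^{-1}\uu_k,\qquad \Lambda\equiv\max_k\sum_i|\uu_k\T\bD_i|^2/\bar\zeta_i^2<\infty .
\]
By \eqref{reg} and Lemma~\ref{lem:local}, we have $\sum_k\zeta_k|v_k|^2\le C\|\s\|^2$ and $\sum_k\zeta_k|\uu_k\T\bD_i|^2\le C\kappa\bar\zeta_i^2$. The Cauchy--Schwarz inequality then gives
\[
|\s\T{\bf R}_i|^2\le C\Big(\sum_k\zeta_k|v_k||\uu_k\T\bD_i|^2\Big)^2\le C\kappa\bar\zeta_i^2\sum_k\zeta_k|v_k|^2|\uu_k\T\bD_i|^2 .
\]
Divide by $\bar\zeta_i^4$ and sum over $i$:
\begin{equation}\label{s1}
\sum_i|\s\T{\bf R}_i|^2/\bar\zeta_i^4\le C\kappa\Lambda\|\s\|^2 .
\end{equation}
Since $\bar\zeta_i\le2\varsigma/\kappa$, \eqref{loo} now gives
\begin{equation}\label{s2}
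\sum_i|\s\T\bD_i|^2/\bar\zeta_i^2\le C(1+\varsigma^2\Lambda/\kappa)\|\s\|^2 .
\end{equation}
Taking $\s=\uu_k$ and maximizing over $k$ yields $\Lambda\le C\kappa+C\varsigma^2\Lambda$. For small $\varsigma$ this means $\Lambda\le2C\kappa$. Substitute this bound into \eqref{s1} and \eqref{s2}.
\end{proof}

From now on $(\omega_i',Y_i')$ is a fresh copy of $(\omega_i,Y_i)$, and $\E'$ integrates over it with $\xi$ fixed. Let $\xi^i$ and $\xi^{i\star}$ be $\xi$ with its $i$th entry replaced by $(\omega_i',Y_i')$ and $(\omega_i',\star)$, respectively. Both are neighbors of $\xi$ on the event $A_i\equiv\{\zeta(Y_i')\le\varsigma/\kappa\}$.

\begin{Lemma}[Cancellation]\label{lem:cancel}
If $\xi$ is good, then
\begin{align*}
\|\E'[1_{A_i}\{\bt^\circ(\xi^i)-\bt^\circ(\xi^{i\star})\}]\|&\le C\sqrt\kappa\,e^{-c_1/\kappa},\\
|\E'[1_{A_i}\{Q(\xi^i)-Q(\xi^{i\star})\}]|&\le Cne^{-c_1/\kappa}.
\end{align*}
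\end{Lemma}

\begin{proof}
Fix $y$, possibly $\star$, with envelope at most $\varsigma/\kappa$. For $|\omega|\le2$, let $\bt(\omega,y)$ be the local root of the neighbor with $i$th entry $(\omega,y)$. By Lemma~\ref{lem:local}, it lies in $\cB(7\rho/2)$, is unique in $\cB(4\rho)$, and has an invertible Jacobian. By the implicit function theorem, it is holomorphic for $|\omega|<2$ and continuous for $|\omega|\le2$.

At $\omega=0$, the root $\bt_{-i}$ and its matrix $\J_{-i}$ do not depend on $y$. Put $t\equiv\uu_i\T\bt_{-i}$. Implicit differentiation and \eqref{key} give
\[
\E'\bt(\omega_i',y)=\bt_{-i}+\J_{-i}^{-1}\uu_i\,\psi_i(y,t).
\]
The first expectation in the lemma is therefore
\[
\J_{-i}^{-1}\uu_i\,\E'[1_{A_i}\{\psi_i(Y_i',t)-\psi_i(\star,t)\}].
\]
The term in braces has mean zero, so $1_{A_i}$ may be replaced by $-1_{A_i^c}$. Lemma~\ref{lem:reg} gives the bound.

The function $Q$ is also holomorphic in $\omega$, and its value at zero does not depend on $y$. Its derivative at zero is $n^{-1}\varpi_i(y,t)+a\psi_i(y,t)$, where
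\[
a=n^{-1}\sum_{k\ne i}\omega_k\varpi_k'(y_k,\uu_k\T\bt_{-i})\,\uu_k\T\J_{-i}^{-1}\uu_i,\qquad |a|\le C\kappa\max_k\zeta_k^2\le Cn .
\]
Since $a$ does not depend on $y$, the same argument applies.
\end{proof}

\section*{Supplement B: Existence of the Local Root}

For an integrable function $F$ of the configuration, put $D_iF(\xi)\equiv\E'\{F(\xi^i)-F(\xi^{i\star})\}$. The law of each entry is affine in $\tau$, so the product rule gives
\begin{equation}\label{interp}
\frac{d}{d\tau}\E_\tau F=\sum_i\E_\tau D_iF .
\end{equation}
Let $\chi_i\equiv1\{\zeta_i\le2C_0\}/\Pr_\tau(\zeta_i\le2C_0)$. It has mean one, and is at most $2$ by Markov's inequality. As $D_iF$ does not depend on the $i$th entry of $\xi$, we may replace $D_iF$ by $\chi_iD_iF$ in \eqref{interp}.

\begin{Lemma}\label{lem:good}
The probability $\Pr_\tau(\xi\text{ is not good})$ is negligible, uniformly in $\tau\in[0,1]$.
\end{Lemma}

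\begin{proof}
\textit{The potential.} Put $\lambda\equiv c_2/\kappa$ and $T\equiv e^{\lambda\rho}$, with $c_2\le c_1$. Then $Te^{-c_1/\kappa}\le1$. Let $\s_1,\ldots,\s_{4n}$ list the vectors $\pm\uu_j$ and $\pm\mathrm i\uu_j$, and let $\ell_a(\bt)\equiv\re(\s_a\T\bt)$. Thus $|\bt|_\infty=\max_a\ell_a(\bt)$. Define
\[
S(\bt)\equiv\sum_{a=1}^{4n}e^{\lambda\ell_a(\bt)},\qquad G(S)\equiv\frac{TS}{T+S}.
\]
Let $F(\xi)\equiv G[S\{\bt^\circ(\xi)\}]$ if the local root exists, and $F(\xi)\equiv T$ otherwise. Then $0\le F\le T$.

We need two derivative bounds. Fix $\bt$ and $\bD$, put $S_x\equiv S(\bt+x\bD)$ for $x\in[0,1]$, and let dots denote derivatives in $x$. We have $\dot S_x^2\le S_x\ddot S_x$ by the Cauchy--Schwarz inequality. Also $S|G''(S)|\le2G'(S)$ and $G'(S)\le T/(T+S)$. With the probability weights $\pi_a\equiv e^{\lambda\ell_a(\bt)}/S_0$, it follows that
\begin{equation}\label{taylor}
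\begin{split}
\Big|\frac{d}{dx}G(S_x)\Big|&\le\lambda T|\bD|_\infty,\\
\Big|\frac{d^2}{dx^2}G(S_x)\Big|&\le\frac{3T\ddot S_x}{T+S_x}\le3\lambda^2e^{2\lambda|\bD|_\infty}G(S_0)\sum_a\pi_a|\s_a\T\bD|^2 .
\end{split}
\end{equation}
We now bound $\sum_i\chi_iD_iF(\xi)$ in three cases.

\textit{Case 1: $\xi$ is good.} The event $A_i^c$ contributes at most $CTe^{-c_1/\kappa}\le C$ to $D_iF$. On $A_i$, expand both $F(\xi^i)$ and $F(\xi^{i\star})$ about $\bt^\circ(\xi)$. The constant terms cancel. By Lemma~\ref{lem:cancel} and \eqref{taylor}, the expected difference of the linear terms is at most $C\lambda\kappa Te^{-c_1/\kappa}\le C$.

By \eqref{taylor} and Lemma~\ref{lem:local}(c), each of the two remainders is at most
\[
C\lambda^2F(\xi)\,\bar\zeta_i^2e^{Cc_2\bar\zeta_i}\sum_a\pi_a\sup\frac{|\s_a\T\bD_i|^2}{\bar\zeta_i^2},
\]
where the supremum is as in Lemma~\ref{lem:sens} and depends only on $\xi$, $i$ and $a$. When $\chi_i\ne0$ we have $\bar\zeta_i\le2C_0+\zeta_i'$. By M.1, $\E'(\bar\zeta_i^2e^{Cc_2\bar\zeta_i})\le C$ for small $c_2$. Sum over $i$, using Lemma~\ref{lem:sens} and $\|\s_a\|^2\le\kappa$, to get
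\[
\sum_i\chi_iD_iF(\xi)\le C_2\lambda^2\kappa F(\xi)+Cn,
\]
where $C_2$ does not depend on $c_2$.

\textit{Case 2: $\xi$ is regular but not good.} No neighbor has a root in $\cB(2\rho)$, since Lemma~\ref{lem:local}(c) would then make $\xi$ good. Every neighbor thus has $T\ge F\ge G(T^2)\ge T-1$. Adding the contribution of $A_i^c$ gives $|D_iF|\le C$.

\textit{Case 3: $\xi$ is not regular.} Here $|D_iF|\le T$. By Lemma~\ref{lem:reg}, this case contributes at most $Cn^2$ to the expectation of the sum.

\textit{Conclusion.} By \eqref{interp},
\[
\frac{d}{d\tau}\E_\tau F\le C_2\lambda^2\kappa\,\E_\tau F+Cn^2 .
\]
By \eqref{start} and Lemma~\ref{lem:reg}, $\E_0F\le4nT^{1/4}+Cn$. Choose $c_2\le\rho/(4C_2)$, so that $e^{C_2\lambda^2\kappa}\le T^{1/4}$. Gronwall's inequality gives $\E_\tau F\le Cn^2T^{1/2}$. A configuration with no root in $\cB(3\rho)$ has $F\ge G(T)=T/2$. By Markov's inequality this has probability at most $Cn^2e^{-c_2\rho/(2\kappa)}$. Together with Lemma~\ref{lem:reg}, this proves the claim.
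\end{proof}

\section*{Supplement C: Proof of Proposition~\ref{prop:unique}}

We work under $\Pr_1$. We show that, outside an event of negligible probability, $\xi$ is good and
\begin{equation}\label{mono}
-\re\{\bD^*\bP(\bt^\circ+\bD)\}\ge\frac{c_0}4\|\bD\|^2
\end{equation}
whenever $\bt^\circ+\bD$ corresponds to a point of $\bG$. This gives uniqueness. By \eqref{cs} and \eqref{reg}, we also have $\|\bP(\bt^\circ+\bD)\|\le C\|\bD\|$. Hence
\[
\|\bD+\epsilon_0\bP(\bt^\circ+\bD)\|^2\le(1-c_0\epsilon_0/2+C\epsilon_0^2)\|\bD\|^2 .
\]
Projection onto a convex set is non-expansive, so the claim about the iteration follows.

\textit{Reduction to a sum of independent terms.} Let $\xi$ be good. Write $t_i=\uu_i\T\bt^\circ$ and $e_i\equiv\uu_i\T\bD$. Then $|e_i|\le D$, the diameter of $\cD$. Let $\Pi_i$ be the nearest-point map onto $\cD_i$, and put
\[
k_i(e)\equiv-\omega_i\int_0^1\psi_i'(Y_i,x\Pi_ie)\,dx,\qquad X_i(e)\equiv k_i(e)-\E k_i(e),\qquad e\in\C .
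\]
The $X_i$ are independent centered random functions. Each is bounded by $C\zeta_i$ and is $C\zeta_i$-Lipschitz. The mean $\E k_i(e)$ is the divided difference of $-\E\psi(Y_i,\cdot)$ between $\w_i\T\bg_0$ and a point of $\cD$. Since $|\w_i\T\bg_0-\nu_i|\le\delta$, M.2 gives $\re\E k_i(e)\ge c_0-C\delta$ for every fixed $e$.

Because $\bP(\bt^\circ)=\0$,
\[
-\bD^*\bP(\bt^\circ+\bD)=-\sum_i|e_i|^2\omega_i\int_0^1\psi_i'(Y_i,t_i+xe_i)\,dx .
\]
We have $t_i+e_i\in\cD_i$, so $|e_i-\Pi_ie_i|\le|t_i|\le5\rho$. By \eqref{reg}, the display differs from $\sum_ik_i(e_i)|e_i|^2$ by at most $C\rho\|\bD\|^2$.

Let $\eta:\C\to[0,1]$ be $(2/\rho)$-Lipschitz, zero for $|e|\le\rho/2$, and one for $|e|\ge\rho$. Put $Z_i(e)\equiv\{X_i(e)-X_i(0)\}\eta(e)|e|^2$. Then
\[
\sum_iX_i(e_i)|e_i|^2=\bD^*\{\J(\0)-\E\J(\0)\}\bD+\sum_i\{X_i(e_i)-X_i(0)\}\{1-\eta(e_i)\}|e_i|^2+\sum_iZ_i(e_i).
\]
By \eqref{reg}, the first two terms have modulus at most $(c_0/8+C\delta)\|\bD\|^2$ and $C\rho\|\bD\|^2$. So far no constant $C$ depends on $\rho$, and we fix $\rho$ so that both terms $C\rho$ are at most $c_0/8$. For \eqref{mono} it then suffices to prove
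\begin{equation}\label{large}
\Big|\sum_iZ_i(\uu_i\T\bD)\Big|\le\frac{c_0}8\|\bD\|^2\quad\text{for all $\bD$ with }\max_i|\uu_i\T\bD|\le D .
\end{equation}
From here on, constants may depend on $\rho$.

\textit{Covering.} The sum in \eqref{large} vanishes if $\|\bD\|\le R_0\equiv\rho/(2\sqrt\kappa)$. For $R=2^jR_0$ with $j\ge1$, consider those $\bD$ in \eqref{large} with $R/2<\|\bD\|\le R$.

The dual Sudakov inequality \citep{pajor} states that, for any norm $\|\cdot\|_\diamond$, the Euclidean unit ball can be covered by $\exp\{C(\E\|{\bf g}\|_\diamond/\epsilon)^2\}$ balls of $\|\cdot\|_\diamond$-radius $\epsilon$, where ${\bf g}$ is standard Gaussian. Apply it on $\C^d=\R^{2d}$ with $\|\bD\|_\diamond=\max_i|\uu_i\T\bD|$, for which $\E\|{\bf g}\|_\diamond\le C\{\kappa\log(n)\}^{1/2}$. Our set then contains a deterministic $\epsilon$-net of size at most $\exp\{CR^2\kappa\log(n)/\epsilon^2\}$.

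Take $\epsilon\le\rho/4$. Let $\bD'$ be the net point for $\bD$, and put $e_i'\equiv\uu_i\T\bD'$. If $|e_i'|<\rho/4$, then $Z_i(e_i)=Z_i(e_i')=0$. Therefore, on regular configurations,
\[
\sum_i|Z_i(e_i)-Z_i(e_i')|\le C\epsilon\sum_i\zeta_i1\{|e_i'|\ge\rho/4\}\le C\epsilon\sum_i\zeta_i|e_i'|^2\le C\epsilon R^2 .
\]
Fix the constant $\epsilon$ so that this is at most $c_0R^2/64$.

At a net point, $\sum_iZ_i(e_i')$ has at most $4R^2/\rho^2$ nonzero terms. They are independent, centered and uniformly sub-exponential. By Bernstein's inequality, the modulus of the sum exceeds $c_0R^2/64$ with probability at most $4e^{-cR^2}$. As $\kappa\log(n)\le Cc_*$, a union bound over the net gives probability at most $4e^{-cR^2/2}$. Summing over $j$ gives $Ce^{-c/\kappa}$. Outside these events the sum in \eqref{large} is at most $c_0R^2/32\le c_0\|\bD\|^2/8$. Lemma~\ref{lem:good} and \eqref{norm} complete the proof. \qed

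\section*{Supplement D: Proofs of Theorems~\ref{thm:rate} to \ref{thm:clt}}

Let $\wh\bt(\bo)$ be the normalized version of $\wh\bg(\bo)$. By Supplement~C, $\{\wh\bt(\bo),\wh\phi(\bo)\}=(\bt^\circ,Q)$ outside an event of negligible probability. Both pairs obey \eqref{crude}, so their fourth moments are bounded by powers of $n$. By the Cauchy--Schwarz inequality, events of negligible probability contribute negligibly to their first and second moments. We may therefore work with $(\bt^\circ,Q)$. For the same reason, the events $\{\xi\text{ is not good}\}$ and $A_i^c$ contribute negligibly below.

\subsection*{D.1 Proof of Theorem~\ref{thm:bias}}

Apply \eqref{interp} to $\bt^\circ$ and to $Q$. By Lemmas~\ref{lem:cancel} and~\ref{lem:good}, both derivatives are negligible, uniformly in $\tau$. It remains to examine $\tau=0$.

On regular configurations with all $y_i=\star$, \eqref{start} gives $\|\bt^\circ\|\le C\sqrt n\,\delta$. By M.2,
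\[
\Big|Q-\phi_0n^{-1}\sum_i\omega_i\Big|\le Cn^{-1}\sum_i(\delta+|\uu_i\T\bt^\circ|)\le C\delta .
\]
Since $\E\omega_i=1$, we conclude that
\begin{equation}\label{biasbd}
\|\E_1\bt^\circ\|\le C\sqrt n\,\delta+Ce^{-c/\kappa},\qquad |\E_1Q-\phi_0|\le C\delta+Ce^{-c/\kappa}.
\end{equation}
Taking real parts and averaging over the $M$ draws preserves these bounds. Now use \eqref{delta} and \eqref{norm}. \qed

\subsection*{D.2 Proof of Theorem~\ref{thm:rate}}

From now on $\tau=1$. The Efron--Stein inequality \citep[Theorem~3.1]{blm} states that $\var(F)\le\sum_i\E\var_i(F)$, where $\var_i$ is the variance over the $i$th entry alone. The quantity $\var_i(F)$ is independent of $\chi_i$, and it is at most $\E'|F(\xi^i)-F(\xi)|^2$. Hence
\begin{equation}\label{es}
\var(F)\le\E\sum_i\chi_i\,\E'|F(\xi^i)-F(\xi)|^2 .
\end{equation}
Note that $\chi_i\E'\bar\zeta_i^4\le C$. Lemma~\ref{lem:sens} then gives
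\begin{equation}\label{varbd}
\var(\s\T\bt^\circ)\le C\|\s\|^2\quad\text{for all }\s\in\C^d .
\end{equation}
By \eqref{norm}, each coordinate of $\wh\bb$ has variance at most $C/n$. Adding the squared bias proves the first claim.

For good $\xi$ and on $A_i$, a Taylor expansion gives
\[
n|Q(\xi^i)-Q(\xi)|\le C\bar\zeta_i^2+|\s\T\bD_i|+C\sum_k\zeta_k^2|\uu_k\T\bD_i|^2,\qquad
\s\equiv\sum_k\omega_k\varpi_k'(Y_k,t_k)\uu_k .
\]
By \eqref{reg}, the last sum is at most $(\varsigma/\kappa)C_1\|\bD_i\|^2\le C\bar\zeta_i^2$. The vector $\s$ depends only on $\xi$, and $\|\s\|^2\le C\sum_k\zeta_k^4$. Lemma~\ref{lem:sens} and \eqref{es} give
\[
\var(Q)\le Cn^{-2}\Big(n+\sum_k\E\zeta_k^4\Big)\le C/n .
\]
With \eqref{biasbd} this proves the second claim. \qed

\subsection*{D.3 Proof of Theorem~\ref{thm:clt}}

\textit{Linear expansion.} Fix a unit vector $\s\in\R^d$. Put $v_i^0\equiv\s\T\HH^{-1}\uu_i$, so that $\sum_i(v_i^0)^2\le C$ and $|v_i^0|\le C\sqrt\kappa$. We claim that
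\begin{equation}\label{lin}
Z\equiv\s\T\bt^\circ-\sum_iv_i^0\omega_i\psi(Y_i,\nu_i)\quad\text{satisfies}\quad\E|Z|^2\le C(\kappa+n\delta^2).
\end{equation}
The sum has mean zero, so \eqref{biasbd} bounds $|\E Z|^2$ as required. It remains to bound $\var(Z)$.

Let $\xi$ be good and let $A_i$ hold. Put $v_i\equiv\s\T\J^{-1}\uu_i$ and $b_i^0\equiv\omega_i'\psi(Y_i',\nu_i)-\omega_i\psi(Y_i,\nu_i)$. By \eqref{loo},
\[
Z(\xi^i)-Z(\xi)=(v_i-v_i^0)b_i+v_i^0(b_i-b_i^0)+\s\T{\bf R}_i,
\]
and $|b_i-b_i^0|\le C\bar\zeta_i(|t_i|+\kappa\bar\zeta_i+\delta)$. Lemma~\ref{lem:sens} and \eqref{es} yield
\[
\var(Z)\le C\,\E\Big[1_{\rm good}\sum_i\{|v_i-v_i^0|^2+(v_i^0)^2|t_i|^2\}\Big]+C(\kappa^2+\delta^2).
\]
The matrix $\J$ is symmetric and $\|\J^{-1}\|\le2/c_0$. Using \eqref{cs},
\[
\sum_i|v_i-v_i^0|^2\le C\|(\J-\HH)\HH^{-1}\s\|^2\le C\|\{\J(\0)-\HH\}\HH^{-1}\s\|^2+C\sum_k\zeta_k|t_k|^2(v_k^0)^2 .
\]
By independence, the first term on the right has expectation at most
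$C\sum_k\|\uu_k\|^2(v_k^0)^2+C\delta^2\le C(\kappa+\delta^2)$. Thus
\[
\var(Z)\le C(\kappa+\delta^2)+C\max_k\E(1_{\rm good}\,\zeta_k|t_k|^2).
\]
By \eqref{biasbd} and \eqref{varbd},
\begin{equation}\label{fit}
\E|\uu_k\T\bt^\circ|^2\le C\kappa(1+n\delta^2).
\end{equation}
The variable $t_k'\equiv\uu_k\T\bt^\circ(\xi^k)$ has the law of $t_k$ and is independent of $\zeta_k$. For good $\xi$ and on $A_k$, Lemma~\ref{lem:local}(c) gives $|t_k|\le|t_k'|+C\kappa\bar\zeta_k$. Hence $\E(1_{\rm good}\zeta_k|t_k|^2)\le C\kappa(1+n\delta^2)$, which proves \eqref{lin}.

\textit{Normal approximation.} Let $\wh\bt$ be the normalized version of $\wh\bg$, and put $\wt\omega_i\equiv M^{-1}\sum_l\re\omega_i^{(l)}$. By \eqref{lin} and convexity,
\[
\E(\s\T\wh\bt-L)^2\le C(\kappa+n\delta^2),\qquad L\equiv\sum_iv_i^0\,\wt\omega_i\,\psi(Y_i,\nu_i).
\]
Since $\E(\re\omega)^2=(\E|\omega|^2+\re\E\omega^2)/2=2$, we have $\E\wt\omega_i^2=1+1/M$. By M.3,
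\[
\var(L)=(1+1/M)\phi_0\,\s\T\HH^{-1}\s\ge c .
\]
The summands of $L$ are independent and centered, and their third absolute moments sum to at most $C\sqrt\kappa$. Apply the Berry--Esseen theorem to $L$, and Chebyshev's inequality to $\s\T\wh\bt-L$ at level $(\kappa+n\delta^2)^{1/3}$. The Kolmogorov distance between $\s\T\wh\bt/\var(L)^{1/2}$ and $\mathcal N(0,1)$ is then at most $C(\kappa+n\delta^2)^{1/3}$.

For a contrast ${\bf a}\in\R^d$, take $\s$ proportional to $(\W\T\W)^{-1/2}{\bf a}$. The corresponding variance for ${\bf a}\T(\wh\bg-\bg_0)$ is
\[
(1+1/M)\phi_0\,{\bf a}\T\Big\{\sum_i\iota(\nu_i)\w_i\w_i\T\Big\}^{-1}{\bf a}.
\]
When the last $K$ entries of ${\bf a}$ vanish, block inversion gives the formula in the theorem.

\textit{Variance estimation.} We have $\w_k\T\wh\bg\in\cI$ for all $k$, so $\wh\HH\equiv\sum_k\iota(\w_k\T\wh\bg)\uu_k\uu_k\T\succeq c\I$. By \eqref{cs} and \eqref{fit},
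\[
\E|\s\T(\wh\HH^{-1}-\HH^{-1})\s|^2\le C\sum_k(v_k^0)^2(\E|\uu_k\T\wh\bt|^2+\delta^2)\to0 .
\]
Finally, $\wh\phi/\phi_0\to1$ in probability by Theorem~\ref{thm:rate}. \qed

\section*{Supplement E: Proofs of the Lower Bounds}

Under S.2, a spline $F=\B(\cdot)\T\ba$ satisfies $\int F^2\asymp\|\ba\|^2/N$, by the stability of the B-spline basis \citep{deboor}. Equivalence of norms for polynomials on each knot interval bounds the total variations of $F$ and $F^2$ by $CN(\int F^2)^{1/2}$ and $CN\int F^2$. For the equally spaced designs below, comparing Riemann sums with integrals therefore gives $n^{-1}\sum_iF(z_i)^2\asymp\|\ba\|^2/N$ when $N\le cn$.

\subsection*{E.1 Proof of Theorem~\ref{thm:lower}}

\textit{The design.} Let ${\bf O}$ be a $p\times p$ orthogonal matrix with columns ${\bf o}_j$ and first row $p^{-1/2}(1,\ldots,1)$. Split the observations into $n/2$ pairs, and distribute the pairs as evenly as possible among $p$ groups. If pair $l$ is in group $j$, set
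\[
z_{2l-1}=z_{2l}=2l/n,\qquad \x_{2l}=-\x_{2l-1}=\sqrt p\,{\bf o}_j .
\]
Group $j$ has $T_j\in[n/(2p),2n/p]$ observations. Then $\|\x_i\|^2=p$, the eigenvalues of $n^{-1}\sum_i\x_i\x_i\T$ lie in $[1/2,2]$, and $\sum_i\x_i\B(z_i)\T=\0$. So C.1 holds.

For $\pi_1,\ldots,\pi_p\in[1/3,2/3]$, let $\bb=p^{-1/2}\sum_j\logit(\pi_j){\bf o}_j$. Then $|\x_i\T\bb|\le\log2$ and
\[
\beta_1=p^{-1}\sum_j\logit(\pi_j).
\]
Each response in group $j$ is Bernoulli with mean $\pi_j$ or $1-\pi_j$. The likelihood is thus a product over $j$ of polynomials of degree $T_j$ in $\pi_j$.

\textit{The priors.} Let $k\equiv1+\max_jT_j$, which is odd and at most $3n/p$. Let $\Lambda_0$ put mass $2^{1-k}\binom kl$ at $1/3+l/(3k)$ for each even $l\in\{0,\ldots,k\}$. Let $\Lambda_1$ do the same for each odd $l$. By the mean value theorem for finite differences, every smooth $F$ satisfies
\[
\int F\,d(\Lambda_1-\Lambda_0)=2^{1-k}(3k)^{-k}F^{(k)}(\pi)\quad\text{for some }\pi\in[1/3,2/3].
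\]
The two laws therefore share all moments of order below $k$. Drawing the $\pi_j$ iid from either one gives the same marginal law $\bar P$ of the data.

For odd $k$ we have $\logit^{(k)}(\pi)=(k-1)!\{\pi^{-k}+(1-\pi)^{-k}\}\ge(k-1)!\,2^{k+1}$. Using $k!\ge(k/e)^k$, the prior means $\mu_0$ and $\mu_1$ of $\beta_1$ satisfy
\[
\varepsilon\equiv\mu_1-\mu_0\ge\frac{4(k-1)!}{(3k)^k}\ge\frac{4}{k(3e)^k}\ge e^{-3k}\ge e^{-9n/p}.
\]

\textit{Conclusion.} An estimator has the same mean under both priors. Its two average biases thus differ by $\varepsilon$, which proves (i).

For (ii), some $l\in\{0,1\}$ has $\bar P(|\check\beta_1-\mu_l|\ge\varepsilon/2)\ge1/2$. Under prior $l$, the variance of $\beta_1$ is at most $1/p$, so $|\beta_1-\mu_l|>\varepsilon/4$ has probability at most $16/(p\varepsilon^2)$. Hence
\[
\sup_\bb\Pr\nolimits_\bb(|\check\beta_1-\beta_1|\ge\varepsilon/4)\ge\frac12-\frac{16}{p\varepsilon^2}.
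\]
If $p\ge36n/\log(n)$, then $\varepsilon\ge n^{-1/4}$. \qed

\subsection*{E.2 Proof of Proposition~\ref{prop:smooth}}

Take $z_i=i/n$ and $x_i=(-1)^i$. For a spline $F$, the sum $|\sum_ix_iF(z_i)|$ is at most the total variation of $F$. So $n^{-1}|\sum_ix_iF(z_i)|\le C(N/n)(\int F^2)^{1/2}$, and C.1 holds for $N\le cn$.

For small $c$, the function $m_1(z)\equiv cn^{-q}\cos(\pi nz)$ lies in the H\"older ball, and $m_1(z_i)=cn^{-q}x_i$. The pairs $(0,m_1)$ and $(cn^{-q},0)$ therefore have the same linear predictors, which satisfy P.2 with $\cI=[-1,1]$. \qed

\begin{thebibliography}{99}\small

\bibitem[Bonhomme et al.(2026)]{bonhomme}
Bonhomme, S., Jochmans, K., Newey, W.~K., and Weidner, M. (2026). Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.

\bibitem[Boucheron et al.(2013)]{blm}
Boucheron, S., Lugosi, G., and Massart, P. (2013). \textit{Concentration Inequalities}. Oxford University Press.

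\bibitem[Cai and Low(2011)]{cailow}
Cai, T.~T. and Low, M.~G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \textit{Annals of Statistics}, 39:1012--1041.

\bibitem[Chang and Kuchibhotla(2026)]{chang}
Chang, W. and Kuchibhotla, A.~K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

\bibitem[Chatterjee and Bose(2005)]{chatterjee}
Chatterjee, S. and Bose, A. (2005). Generalized bootstrap for estimating equations. \textit{Annals of Statistics}, 33:414--436.

\bibitem[Chernozhukov et al.(2013)]{cfhn}
Chernozhukov, V., Fern\'andez-Val, I., Hahn, J., and Newey, W. (2013). Average and quantile effects in nonseparable panel models. \textit{Econometrica}, 81:535--580.

\bibitem[de Boor(1978)]{deboor}
de Boor, C. (1978). \textit{A Practical Guide to Splines}. Springer.

\bibitem[Dhaene and Weidner(2023)]{dhaene}
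Dhaene, G. and Weidner, M. (2023). Approximate functional differencing. arXiv:2301.13736.

\bibitem[El Karoui et al.(2013)]{elkaroui}
El Karoui, N., Bean, D., Bickel, P.~J., Lim, C., and Yu, B. (2013). On robust regression with high-dimensional predictors. \textit{Proceedings of the National Academy of Sciences}, 110:14557--14562.

\bibitem[Gourieroux et al.(1993)]{gourieroux}
Gourieroux, C., Monfort, A., and Renault, E. (1993). Indirect inference. \textit{Journal of Applied Econometrics}, 8:S85--S118.

\bibitem[He and Shao(2000)]{heshao}
He, X. and Shao, Q.-M. (2000). On parameters of increasing dimensions. \textit{Journal of Multivariate Analysis}, 73:120--135.

\bibitem[Jiao and Han(2020)]{jiao}
Jiao, J. and Han, Y. (2020). Bias correction with jackknife, bootstrap, and Taylor series. \textit{IEEE Transactions on Information Theory}, 66:4392--4418.

\bibitem[Koltchinskii(2022)]{kolt}
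Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. \textit{Annals of Statistics}, 50:2386--2415.

\bibitem[Lepski et al.(1999)]{lepski}
Lepski, O., Nemirovski, A., and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \textit{Probability Theory and Related Fields}, 113:221--253.

\bibitem[Lin et al.(2024)]{lin}
Lin, L., Su, F., Mou, W., Ding, P., and Wainwright, M.~J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for $Z$-estimators. arXiv:2411.02909.

\bibitem[Novick and Stefanski(2002)]{novick}
Novick, S.~J. and Stefanski, L.~A. (2002). Corrected score estimation via complex variable simulation extrapolation. \textit{Journal of the American Statistical Association}, 97:472--481.

\bibitem[Pajor and Tomczak-Jaegermann(1986)]{pajor}
Pajor, A. and Tomczak-Jaegermann, N. (1986). Subspaces of small codimension of finite-dimensional Banach spaces. \textit{Proceedings of the American Mathematical Society}, 97:637--642.

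\bibitem[Portnoy(1988)]{portnoy}
Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. \textit{Annals of Statistics}, 16:356--366.

\bibitem[Robins et al.(2008)]{robins}
Robins, J., Li, L., Tchetgen, E., and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In \textit{Probability and Statistics: Essays in Honor of David A. Freedman}, pages 335--421. Institute of Mathematical Statistics.

\bibitem[Stefanski(1989)]{stefanski}
Stefanski, L.~A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \textit{Communications in Statistics, Theory and Methods}, 18:4335--4358.

\bibitem[Sur and Cand\`es(2019)]{sur}
Sur, P. and Cand\`es, E.~J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \textit{Proceedings of the National Academy of Sciences}, 116:14516--14525.

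\bibitem[Tropp(2012)]{tropp}
Tropp, J.~A. (2012). User-friendly tail bounds for sums of random matrices. \textit{Foundations of Computational Mathematics}, 12:389--434.

\bibitem[Zhang et al.(2026)]{zhang}
Zhang, Y., Ma, Y., Cai, T., He, X., and Guerrier, S. (2026). Calibrated estimation and inference for semiparametric regression models. arXiv:2605.08656.

\end{thebibliography}

\end{document}
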